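\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Rich crossings and the least possible metric discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Phi$ be positive and nondecreasing. We show that there are integers $n_1<n_2<\cdots$ for which the discrepancy of $(n_kx)$ satisfies $ND_N(x)=O(\Phi(N))$ on a set of positive measure if and only if
\[
\sum_{N}\frac1{N\Phi(N)}<\infty\qquad\text{and}\qquad \liminf_{N\to\infty}\frac{\Phi(N)}{\log N\log\log N}>0.
\]
In that case $n_k=k$ obeys the bound almost everywhere. Thus Khinchin's lower bound for Kronecker sequences holds for every increasing sequence of integers. The proof rests on a sharp weak-type estimate for a GCD sum over triples and on a refinement of Schmidt's theorem on irregularities of distribution.
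\end{abstract}
\maketitle

\section{Introduction}

Given integers $n_1<n_2<\cdots$ and $x$ in $\T=\mathbb R/\mathbb Z$, set
\[
\Delta_N(x):=ND_N(x)=\sup_{\omega}\big|\#\{k\le N:\ n_kx\in\omega\}-N|\omega|\big|,
\]
the supremum being over all arcs $\omega$. Weyl proved that $\Delta_N(x)=o(N)$ almost everywhere. The search for quantitative forms of this fact led Koksma to the GCD sums
\begin{equation}\label{gcd}
\sum_{k,\ell=1}^N\frac{(\gcd(n_k,n_\ell))^{2\alpha}}{(n_kn_\ell)^\alpha},
\end{equation}
which G\'al \cite{G} estimated for $\alpha=1$. Two extremal questions arise: how fast, and how slowly, can $\Delta_N(x)$ grow for a typical $x$? On the first, see Baker \cite{Ba} and Berkes and Philipp \cite{BP}, and \cite{ABS, LR} for the role of \eqref{gcd} in the companion problem about sums of dilated functions. This paper answers the second.

\begin{theorem}\label{main}
For a positive nondecreasing function $\Phi$, the following are equivalent.
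\begin{enumerate}
\item[(i)] For some strictly increasing sequence of integers, $\Delta_N(x)=O_x(\Phi(N))$ on a set of positive measure.
\item[(ii)] For $n_k=k$, we have $\Delta_N(x)=O_x(\Phi(N))$ almost everywhere.
\item[(iii)] $\displaystyle\sum_{N}\frac1{N\Phi(N)}<\infty$ and $\displaystyle\liminf_{N\to\infty}\frac{\Phi(N)}{\log N\log\log N}>0$.
\end{enumerate}
\end{theorem}

The new assertion is that (i) implies (iii); the case $n_k=k$ is classical. For that sequence and a nondecreasing $g$, Khinchin's work \cite{Kh} shows that $\Delta_N(x)=O(\log N\, g(\log\log N))$ almost everywhere exactly when $\sum 1/g(n)<\infty$. Kesten \cite{Ke} proved that $\Delta_N/(\log N\log\log N)$ then tends to $2/\pi^2$ in measure, and Beck \cite{Be} extended Khinchin's theorem to Kronecker sequences in higher dimensions.

For an arbitrary sequence, the best earlier lower bound that we know is Schmidt's \cite{S}: $\limsup\Delta_N/\log N>0$. It holds for any points whatsoever, and it leaves open whether some $(n_k)$ could produce a low-discrepancy sequence for almost every $x$. Theorem~\ref{main} rules this out.

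Aistleitner, Hofer, and Larcher \cite{AHL, AL} obtained metric lower bounds of power size when the $L^1$ norms of the associated exponential sums are large. Their method uses \eqref{gcd} with $\alpha=1/2$ to control overlaps between dilated sets. At this exponent Bondarenko and Seip \cite{BS} proved the bound
\[
N\exp\Big(C\sqrt{\log N\log\log\log N/\log\log N}\Big),
\]
and it is now known to be sharp for the right value of $C$ \cite{BS2, BT}. Such losses exceed every power of $\log N$, whereas Theorem~\ref{main} tolerates only a constant factor. We therefore replace \eqref{gcd} by a sum that takes account of additive structure.

The paper is arranged as follows. Section~\ref{idea} introduces this sum and its geometric meaning. Section~\ref{statement} states two estimates, one for each condition in (iii). They are proved in Sections~\ref{lemmas}--\ref{proofB}, and Theorem~\ref{main} is deduced in Section~\ref{proofmain}. Section~\ref{remarks} records two by-products and what remains open.

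\section{Crossings and a GCD sum over triples}\label{idea}

We write $e(t)=e^{2\pi it}$, $\|t\|$ for the distance to the nearest integer, and $|E|$ for Lebesgue measure. A \emph{dyadic} number is an integer power of $2$. Implied constants without subscripts are absolute.

Let $A$ be a set of at most $L$ integers, and picture $a\in A$ as the line $\theta=ax$ on $\T^2$. A \emph{crossing} is a triple $(a,b,\xi)$ with $a<b$ in $A$ and $\xi\in\T$ such that $(b-a)\xi=0$. Its \emph{weight} is $1/(b-a)$, so the crossings of each pair have total weight $1$. For $0<\varepsilon<1/2$, the crossing is \emph{$\varepsilon$-active} at $x$ if $\|x-\xi\|\le\varepsilon/(b-a)$. This happens on an arc whose length is $2\varepsilon$ times the weight. A pair $a<b$ has exactly one $\varepsilon$-active crossing at $x$ if $\|(b-a)x\|\le\varepsilon$, and none otherwise.

We call $(a,b,\xi)$ \emph{$U$-rich} if
\[
\#\Big\{c\in A\cap[a,b]:\ \|(c-a)\xi\|\le\frac{U}{16L}\Big\}\ge U .
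\]
Lemma~\ref{rich} will show that the $U$-rich crossings have total weight at most $96L^2/U$. The crossings of $a$ and $b$ that lie on the line of $c$ have total weight $\gcd(c-a,b-a)/(b-a)$. Summation over $3\le U\le L$ therefore gives
\begin{equation}\label{triple}
\sum_{\substack{a,b,c\in A\\ a<c<b}}\frac{\gcd(c-a,b-a)}{b-a}\le 96L^2\log L,
\end{equation}
which has the right order for $A=\{1,\dots,L\}$. What we need is the weak-type bound behind \eqref{triple}, since it contains no logarithm.

Its use is the following. The number of points $ax$ in a random arc with expected count $\lambda$ has variance about $\lambda$. A priori, this variance could come from very large clusters at very few $x$, which would be useless for a metric theorem. The bound for rich crossings shows that most of it comes from counts of size $O(\lambda)$ when $\lambda\ge1$.

\section{Statement of the two main estimates}\label{statement}

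From now on $n_1<n_2<\cdots$ are arbitrary integers, and
\[
\Delta_N^*(x):=\max_{n\le N}\Delta_n(x)\ge1 .
\]

\begin{theorem}\label{thmA}
For every set $G\subset\T$ of positive measure,
\[
\sum_{N=1}^\infty\frac1{N\sup_{x\in G}\Delta_N^*(x)}\ll|G|^{-3}.
\]
\end{theorem}

\begin{theorem}\label{thmB}
There is an absolute constant $c_0>0$ such that, for $N\ge3$,
\[
\big|\{x\in\T:\ \Delta_N^*(x)\le c_0\log N\log\log N\}\big|\ll(\log N)^{-1/8}.
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $\Phi$ be positive and nondecreasing with $\sum1/(N\Phi(N))=\infty$. Then, for almost every $x$,
\[
\limsup_{N\to\infty}\frac{\Delta_N(x)}{\Phi(N)}=\infty
\qquad\text{and}\qquad
\liminf_{N\to\infty}\frac{\Delta_N^*(x)}{\log N\log\log N}\ge\frac{c_0}2 .
\]
\end{corollary}

Indeed, by Theorem~\ref{thmA}, each set $\{x:\Delta_N(x)\le C\Phi(N)\text{ for all }N\}$ is null. The second assertion follows from Theorem~\ref{thmB}, the Borel--Cantelli lemma along $N=2^{2^i}$, and the monotonicity of $\Delta^*_N$.

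\section{Three lemmas on crossings}\label{lemmas}

In the first two lemmas, $A$ is a set of at most $L$ integers, and $R_U(x,\varepsilon)$ is the number of $U$-rich crossings that are $\varepsilon$-active at $x$. No crossing is $U$-rich if $U>L$.

\begin{lemma}\label{rich}
Let $0<U\le L$ and $\delta:=U/(16L)$. Set $Y(x,\theta):=\#\{c\in A:\|cx-\theta\|\le3\delta\}$ and $y:=6\delta\,\#A$. Then
\begin{equation}\label{Rvar}
R_U(x,\delta)\le\frac2\delta\int_\T(Y(x,\theta)-y)^2\,d\theta ,
\end{equation}
and the $U$-rich crossings have total weight at most $96L^2/U$.
\end{lemma}

\begin{proof}
Suppose that $(a,b,\xi)$ is $U$-rich and $\delta$-active at $x$, and that $\|ax-\theta\|\le\delta$. Every $c$ counted in the definition of richness, including $a$ and $b$, satisfies
\[
\|cx-\theta\|\le\|(c-a)\xi\|+(c-a)\|x-\xi\|+\|ax-\theta\|\le3\delta .
\]
Hence $Y(x,\theta)\ge U$. Since $y\le3U/8$, the number of such crossings at $(x,\theta)$ is at most $Y^2\one_{Y\ge U}\le4(Y-y)^2$. Integration in $\theta$ gives \eqref{Rvar}.

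The functions $cx-\theta$ on $\T^2$ are uniformly distributed and pairwise independent, so $\iint(Y-y)^2\le y$. Integrating \eqref{Rvar} in $x$, we find that the total weight is at most $y/\delta^2\le96L^2/U$.
\end{proof}

Comparing incidences at two widths by orthogonality goes back to Roth's work on Heilbronn's problem \cite{R}; see also the high--low method of \cite{GSW}. The next lemma has the form of the Szemer\'edi--Trotter bound for rich points.

\begin{lemma}\label{cluster}
Let $0<\varepsilon<1/2$ and $U\ge\max(2,32L\varepsilon)$. Set $Z(x,\theta):=\#\{a\in A: ax\in[\theta,\theta+\varepsilon)\}$.
\begin{enumerate}
\item[(a)] For each $x$ and $a$, fewer than $U$ crossings $(a,b,\xi)$ are $\varepsilon$-active at $x$ without being $U$-rich.
\item[(b)] We have
\[
\int_\T Z^2\one_{Z\ge2U}\,d\theta\le8\varepsilon R_U(x,\varepsilon),
\qquad
\iint_{\T^2}Z^2\one_{Z\ge2U}\,d\theta\,dx\ll\frac{(L\varepsilon)^2}U .
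\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(a,b,\xi)$ be $\varepsilon$-active at $x$. If $a\le c\le b$ and $\|(c-a)x\|\le\varepsilon$, then $\|(c-a)\xi\|\le2\varepsilon\le U/(16L)$. The crossing is therefore $U$-rich if $A$ contains at least $U$ such $c$. Listing the possible $b$ in increasing order, we get (a).

Now suppose that $Z\ge2U$, and list in increasing order the elements counted by $Z$. The $i$th and $j$th have an $\varepsilon$-active $U$-rich crossing whenever $j-i+1\ge U$. There are at least $(Z-U)^2/2\ge Z^2/8$ such pairs. A given pair is counted for a set of $\theta$ of measure at most $\varepsilon$. This proves the first inequality in (b), and the second follows from Lemma~\ref{rich}.
\end{proof}

For the third lemma, let $N=2^J$ with $J$ large, and let $V$ be the dyadic number with $J^{1/8}/2<V\le J^{1/8}$. Let $\mathcal H$ be the set of dyadic numbers in $[4V,N/V]$, so that $J/2\le\#\mathcal H\le J$. A \emph{dyadic block} of size $L$ is a set $I=\{jL+1,\dots,(j+1)L\}\subset\{1,\dots,N\}$, where $L\ge1$ is dyadic. Its crossings are those of $\{n_k:k\in I\}$.

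\begin{lemma}\label{bumps}
Fix a dyadic $\lambda\in[1,V]$. For each $H\in\mathcal H$ and each crossing $v$ of a dyadic block of size $\lambda H$, let $\varphi_{H,v}$ be a real function on $\T$ of mean zero and total variation at most $1$, vanishing where $v$ is not $(V/H)$-active. Then
\[
\Big\|\sum_{H,v}\varphi_{H,v}\Big\|_{L^1}\ll\frac{NJ}V .
\]
\end{lemma}

\begin{proof}
We have $|\varphi_{H,v}|\le1$, so $\|\varphi_{H,v}\|_{L^1}$ is at most $2V/H$ times the weight of $v$. Put $U:=32V^3$. Discard the crossings $v=(n_k,n_\ell,\xi)$ with $\ell-k<H/V^2$, and those that are $U$-rich in their block. By Lemma~\ref{rich}, the discarded weight is at most $4NH/V^2$ for each $H$. These terms contribute $O(NJ/V)$.

For dyadic $s$, let $F_s$ be the sum of the remaining terms with $s\le H(n_\ell-n_k)<2s$, and let $\nu_s$ be their number. If $(k,\ell)$ remains for $H$ and $(k,\ell')$ remains for some $H'\ge2V^3H$, then $\ell'>\ell$, and hence $H'(n_{\ell'}-n_k)>2H(n_\ell-n_k)$. So only $O(\log V)$ values of $H$ occur for given $k$ and $s$. By Lemma~\ref{cluster}(a), any $x$ lies in $O(NU\log V)=O(NV^4)$ of the arcs of activity belonging to $F_s$.

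Each term of $F_s$ has a primitive that is supported on its arc and bounded by $2V/s$. Thus $F_s$ has a primitive that is $O(NV^5/s)$, and integration by parts gives $|\int F_sF_{s'}|\ll\nu_sNV^5/s'$. The total weight for a given $H$ is at most $N\lambda H/2$, so $\sum_s\nu_s/s\le NVJ$. Summing over $s\le s'$, we get
\[
\int_\T\Big(\sum_sF_s\Big)^2\ll N^2V^6J\le(NJ/V)^2 .\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thmA}}\label{proofA}

If the discrepancy is small on $G$, then the off-diagonal terms of a squared Weyl sum must cancel the diagonal on $G$. We will show that this forces $\one_G$ to have Littlewood--Paley mass at many scales.

\subsection*{The scales of $G$}
Fix a smooth real function $\kappa$ that equals $1$ on $[1,8]$ and vanishes outside $[1/2,16]$. For dyadic $s\ge1$, set
\[
g_s(x):=\sum_m\kappa(m/s)\widehat{\one_G}(m)e(mx),\qquad
\rho_s(x):=1+s\dist(x,G),\qquad
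\beta_s:=\int_\T|g_s|^2\rho_s^2 .
\]
Parseval's identity gives $\sum_s\int|g_s|^2\ll1-|G|$. The convolution kernel defining $g_s$ is $O(s(1+s\|x\|)^{-4})$, so $|g_s|\ll\rho_s^{-3}$. Hence $|g_s|^2\rho_s^2\ll|g_s|^2+\rho_s^{-4}\one_{\rho_s>2}$. The sum of the last term over $s$ is bounded and vanishes on $G$. Therefore
\begin{equation}\label{beta}
\sum_s\beta_s\ll1-|G|\le1 .
\end{equation}

Set $\phi(t):=\min(t^{1/2},t^{3/2})$. In this section $V\ge1$ is arbitrary, and $J$ denotes the number of dyadic $H$ with $2\le H\le N/V^2$. We will prove that
\begin{equation}\label{key}
\sup_G\Delta_N^*\le V\quad\Longrightarrow\quad |G|^3J\ll1+\Sigma(V),\qquad \Sigma(V):=\sum_s\phi(V\beta_s).
\end{equation}
This suffices. Indeed, $\log 2N\ll J+\log2V$, so the $N$ with $V/2<\sup_G\Delta_N^*\le V$ contribute
\[
\ll|G|^{-3}\,\frac{\log2V+\Sigma(V)}V
\]
to the series in Theorem~\ref{thmA}. We sum over dyadic $V\ge1$, using $\sum_V\phi(V\beta)/V\ll\beta$ and \eqref{beta}.

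Assume from now on that $\sup_G\Delta_N^*\le V$, and put $A:=\{n_1,\dots,n_N\}$.

\subsection*{Smoothed sums near $G$}
Fix a smooth function $w$ that is positive on $(1,2)$ and vanishes elsewhere. For dyadic $H\ge2$, set
\[
\chi_H(t):=\frac1H\sum_hw(h/H)e(ht),\qquad \psi_H(t):=\frac1H\sum_hw(h/H)^2e(ht).
\]
Then $\psi_H(0)\asymp1$. If $f$ is either function, then $f$ has mean zero, and Poisson summation gives $\int|f^{(j)}|\ll H^{j-1}$ for $j=0,1,2$.

Let $B\subset A$ be a set of consecutive terms of the sequence. For $y\in G$, the points $by$, $b\in B$, have unnormalized discrepancy at most $2V$. By Koksma's inequality,
\begin{equation}\label{koksma}
\sum_{b\in B}f(by-\theta)\ll V,\qquad \sum_{b\in B}f'(by-\theta)\ll HV\qquad(y\in G,\ \theta\in\T).
\end{equation}
Let $b_0:=\min B$ and $x=y+\eta$. Then
\[
f(bx-\theta)=f(by+b_0\eta-\theta)+\eta\int_{b_0}^bf'(by+u\eta-\theta)\,du .
\]
Sum over $b$, and apply \eqref{koksma} to the sets $\{b\in B:b>u\}$. If $B$ has diameter at most $d$ and $s=Hd$, we obtain
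\begin{equation}\label{near}
\sum_{b\in B}f(bx-\theta)\ll V\rho_s(x)\qquad(x,\theta\in\T).
\end{equation}
We will also use the energy
\begin{equation}\label{energy}
\begin{split}
E_B(x):=\sum_{a,b\in B}\psi_H((b-a)x)&=\frac1H\sum_hw(h/H)^2\Big|\sum_{b\in B}e(hbx)\Big|^2\\
&=H\int_\T\Big|\sum_{b\in B}\chi_H(bx-\theta)\Big|^2d\theta .
\end{split}
\end{equation}
Its integral over $\T$ is $\psi_H(0)\#B$.

\subsection*{Whitney pairs}
A \emph{Whitney pair} $(P,Q)$ of dyadic length $d\ge1/2$ consists of two non-adjacent intervals of the form $[jd,(j+1)d)$, with $P$ to the left of $Q$, whose dyadic parents are adjacent. For integers $a<b$, exactly one Whitney pair has $a\in P$ and $b\in Q$, and then $d<b-a<4d$. Each interval belongs to three pairs. We keep only those pairs in which both intervals meet $A$. We write $p$ for the smaller and $q$ for the larger of $\#(A\cap P)$ and $\#(A\cap Q)$.

Set
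\[
X(x)=X_{H,P,Q}(x):=\sum_{a\in A\cap P}\sum_{b\in A\cap Q}\psi_H((b-a)x).
\]
Then $E_A=N\psi_H(0)+2\operatorname{Re}\sum_{P,Q}X$. On $G$ we have $E_A\ll HV^2$, by \eqref{koksma} and \eqref{energy}. Integrating over $G$ and summing over the $J$ values of $H$, we find that
\begin{equation}\label{start}
|G|NJ\ll N+\sum_{H,P,Q}\Big|\int_GX\Big| .
\end{equation}

Fix $H$, $P$, $Q$, and put $s:=Hd$ and $\lambda:=q/H$. The spectrum of $X$ lies in $[s,8s]$, so
\[
\Big|\int_GX\Big|^2=\Big|\int_\T X\overline{g_s}\Big|^2\le\beta_s\mathcal I,\qquad \mathcal I:=\int_\T|X|^2\rho_s^{-2}.
\]
From $|X|^2\le E_{A\cap P}E_{A\cap Q}$, the bound $\int|\psi_H|\ll1/H$, and \eqref{near}, we get
\begin{equation}\label{Xbounds}
\int_\T|X|\ll\min(\sqrt{pq},\,p\lambda),\qquad |X|\ll\min(pV,\,HV^2)\rho_s^2 .
\end{equation}
Consequently,
\begin{equation}\label{I12}
\mathcal I\ll q^2V(p/q)^{3/2},\qquad \mathcal I\ll q^2V\cdot\frac V\lambda .
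\end{equation}

When $\lambda\le V$ we use Lemma~\ref{cluster} instead of the last bound. Let $B$ be $A\cap P$ or $A\cap Q$, and apply the lemma to $B$ with
\[
L=q,\qquad\varepsilon=\frac1{4H},\qquad U=8\sqrt{V\max(1,\lambda)} .
\]
The Fourier coefficients of an arc of length $\varepsilon$ have modulus $\gg1/H$ for $H\le h\le2H$. Hence, by Parseval's identity,
\[
E_B\ll H\int_\T(Z-\varepsilon\#B)^2\,d\theta\ll Uq+H\int_\T Z^2\one_{Z\ge2U}\,d\theta .
\]
Thus $|X|\ll Uq+r(x)$, where $r\ge0$ and $\int r\ll q\lambda/U$. With \eqref{Xbounds}, this gives
\begin{equation}\label{I3}
\mathcal I\ll Uq\int_\T|X|+qV\int_\T r\ll q^2\Big(U\min(1,\lambda)+\frac{V\lambda}U\Big)\ll q^2V\Big(\frac\lambda V\Big)^{1/2}.
\end{equation}

Put $\mu(t):=\min(t,1/t)^{1/36}$. Take the geometric mean of the first bound in \eqref{I12}, with weight $8/9$, and either the second bound or \eqref{I3}, with weight $1/9$. The result is
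\begin{equation}\label{term}
\Big|\int_GX\Big|\ll p^{2/3}q^{1/3}(V\beta_s)^{1/2}\,\mu\Big(\frac q{HV}\Big).
\end{equation}

\subsection*{Summation}
We need two counting estimates, the first for fixed $H$ and the second for fixed $s$:
\begin{equation}\label{counts}
\sum_{P,Q}p\,\mu\Big(\frac q{HV}\Big)\ll N,
\qquad
\sum_{H,P,Q:\ Hd=s}q\,\mu\Big(\frac q{HV}\Big)\ll N .
\end{equation}

For the first, fix a dyadic $t\ge1$. For $a\in A$, let $T_a$ be the longest dyadic interval that contains $a$, contains fewer than $2t$ points of $A$, and has length at most $n_N-n_1+1$. These intervals are equal or disjoint. If $a$ and $b$ lie in the two members of a Whitney pair with $q<2t$, then these members are contained in $T_a$ and $T_b$. The distance between $T_a$ and $T_b$ is then at most twice the smaller of their lengths. Given the point with the shorter interval, there are at most $7$ choices for the other interval, and hence at most $14t$ for the other point. It follows that $\sum_{t\le q<2t}p\le14N$. Summing over $t$ gives the first estimate.

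For the second, let $T(a,d)$ be the dyadic interval of length $d$ containing $a$. The sum is at most
\[
3\sum_{a\in A}\sum_H\mu\Big(\frac{\#(A\cap T(a,s/H))}{HV}\Big).
\]
The argument of $\mu$ is at least halved when $H$ is doubled, so the inner sum is bounded.

We now insert \eqref{term} in \eqref{start}. When $V\beta_s>1$ we use $p\le q$, and to the other terms we apply H\"older's inequality with exponents $3/2$ and $3$. By \eqref{counts},
\[
|G|NJ\ll N+N\Sigma(V)+(NJ)^{2/3}(N\Sigma(V))^{1/3}.
\]
This proves \eqref{key}, and with it Theorem~\ref{thmA}. \qed

\section{Proof of Theorem~\ref{thmB}}\label{proofB}

We start with a deterministic inequality. Let $N=2^J$ and $x_1,\dots,x_N\in[0,1)$, and set
\[
f_n(\theta):=\#\{k\le n:x_k\le\theta\}-n\theta,\qquad \Delta:=\max_{n\le N}\sup_\theta|f_n(\theta)|.
\]
For a dyadic block $I$ of size $L\ge2$, let $F_I$ be the average of $f_n$ over the second half of $I$ minus its average over the first half. Then
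\[
F_I(\theta)=\sum_{k\in I}\tau_k(\one_{x_k\le\theta}-\theta),\qquad 0\le\tau_k\le1,\qquad\sum_{k\in I}\tau_k=\frac L2,
\]
where $\tau_k$ depends only on $k$ and $I$. For a dyadic interval $\omega\subset[0,1)$, let $\gamma(F,\omega)$ be the average of a function $F$ over the right half of $\omega$ minus its average over the left half. Finally, put
\[
m(I,\omega):=\#\{k\in I:x_k\in\omega\}+|\omega|\,\#I .
\]

\begin{lemma}\label{schmidt}
Summing over all dyadic blocks of size at least $2$ and all dyadic intervals, we have
\[
\sum_I\sum_\omega\#I\cdot|\omega|\,\frac{\gamma(F_I,\omega)^2}{m(I,\omega)}\ll N\Delta .
\]
\end{lemma}

The empty rectangles $I\times\omega$ alone give Schmidt's bound $\Delta\gg\log N$. The recursion for maxima in the proof is of the kind used by Schmidt \cite{S} and by Tijdeman and Wagner \cite{TW}. The point of the lemma is that rectangles of all areas contribute simultaneously.

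\begin{proof}
Let $M_I:=\max_{n\in I}f_n$. Fix $r\ge1$. For $n$ in a block $I$ of size $L$, let $I(n)$ be the dyadic block of size $\max(1,2^{-r}L)$ containing $n$. Define $F_I^{(r)}$ in the same way as $F_I$, with $M_{I(n)}$ in place of $f_n$. Since $M_I$ dominates the averages over both halves,
\[
\frac12|F_I^{(r)}|\le M_I-\frac1L\sum_{n\in I}M_{I(n)} .
\]
The quantity $\sum_{\#I=L}L\int_0^1M_I$ is nondecreasing in $L$ and lies in $[-N\Delta,N\Delta]$. By telescoping,
\begin{equation}\label{tele}
\sum_I\#I\int_0^1|F_I^{(r)}|\le4rN\Delta .
\end{equation}

The function $M_{I(n)}-f_n=\max_{n'\in I(n)}(f_{n'}-f_n)$ has oscillation at most $m(I(n),\omega)$ on $\omega$, and it vanishes if $I(n)=\{n\}$. Averaging over $n$, we get
\[
|\gamma(F_I^{(r)},\omega)-\gamma(F_I,\omega)|\le2^{1-r}m(I,\omega).
\]
Fix $I$, and let $\Omega_r$ be the set of $\omega$ with
\[
2^{2-r}m(I,\omega)<|\gamma(F_I,\omega)|\le2^{3-r}m(I,\omega).
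\]
Since $|\gamma(F_I,\omega)|\le m(I,\omega)$, the sets $\Omega_r$ with $r\ge3$ account for all nonzero terms. For $\omega\in\Omega_r$ we have $|\gamma(F_I^{(r)},\omega)|\ge2^{1-r}m(I,\omega)$, and hence $|\omega|m(I,\omega)\le2^r\int_\omega|F_I^{(r)}|$. Moreover, every dyadic interval $\omega$ satisfies
\[
\sum_{\omega'\subseteq\omega}|\omega'|m(I,\omega')=2|\omega|m(I,\omega).
\]
Applying these facts to the maximal elements of $\Omega_r$, which are disjoint, we obtain
\[
\sum_{\omega\in\Omega_r}|\omega|\frac{\gamma(F_I,\omega)^2}{m(I,\omega)}\ll2^{-r}\int_0^1|F_I^{(r)}| .
\]
The lemma follows from \eqref{tele}, because $\sum r2^{-r}<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
By monotonicity we may assume that $N=2^J$ with $J$ large. Let $V$ and $\mathcal H$ be as in Lemma~\ref{bumps}, and put $K:=2^{18}$. Let $\Lambda_H$ be the tent function of height $1$ on the arc $[0,1/H]$. For dyadic $\lambda\in[1,V]$, $H\in\mathcal H$, and a dyadic block $I$ of size $L=\lambda H$, set
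\begin{gather*}
\gamma(x,\theta):=\sum_{k\in I}\tau_k\Big(\Lambda_H(n_kx-\theta)-\frac1{2H}\Big),\\
Z(x,\theta):=\#\{k\in I:n_kx\in[\theta,\theta+1/H)\},\qquad
S_{H,I}(x):=H\int_\T\gamma^2\one_{Z<2K\lambda}\,d\theta .
\end{gather*}
Apply Lemma~\ref{schmidt} to the points $n_kx-\alpha$ and integrate over $\alpha\in\T$. Since $L/(Z+\lambda)\ge H/(3K)$ when $Z<2K\lambda$, we get
\begin{equation}\label{upper}
\sum_\lambda\sum_{H,I}S_{H,I}(x)\ll N\Delta_N^*(x)\qquad(x\in\T).
\end{equation}

To bound the left-hand side from below, fix $\lambda$. We write $\mathcal E$ for any function of $x$, depending on $H$ and $I$, whose sum over $H$ and $I$ has $L^1$ norm $O(NJ/V)$.

Let $u$ be a real function of mean zero, supported on an arc of length at most $V/H$, with $\int|u|\ll1/H$ and $\Var u\ll1$. For weights $\sigma_k\in[0,1]$, we claim that
\begin{equation}\label{diag}
H\int_\T\Big(\sum_{k\in I}\sigma_ku(n_kx-\theta)\Big)^2d\theta=H\|u\|_{L^2}^2\sum_{k\in I}\sigma_k^2+\mathcal E .
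\end{equation}
Indeed, the function $t\mapsto H\int u(\theta)u(\theta+t)\,d\theta$ has mean zero and variation $O(1)$, and it vanishes for $\|t\|>V/H$. Each off-diagonal term therefore splits into a sum over crossings to which Lemma~\ref{bumps} applies.

Take first $u(t)=\Lambda_H(t)-\Lambda_H(t-1/H)$ and $\sigma_k=\tau_k$. The inner sum on the left of \eqref{diag} is then $\gamma(x,\theta)-\gamma(x,\theta+1/H)$. Since $H\|u\|_{L^2}^2=2/3$ and $\sum\tau_k^2\ge L/4$, we find that
\begin{equation}\label{total}
H\int_\T\gamma^2\,d\theta\ge\frac L{24}+\mathcal E .
\end{equation}

It remains to remove the large clusters. Put $U:=K\lambda$ and $\delta:=U/(16L)=K/(16H)$, and let $R_U$, $Y$, and $y$ refer to the set $\{n_k:k\in I\}$. Since $|\gamma|\le\max(Z,\lambda)$, Lemma~\ref{cluster}(b) gives
\begin{equation}\label{bad}
H\int_\T\gamma^2\one_{Z\ge2U}\,d\theta\le8R_U(x,1/H)=\frac{128}KR_U(x,\delta)+\mathcal E .
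\end{equation}
The equality holds by Lemma~\ref{bumps}, because the contribution of each rich crossing to $R_U(x,1/H)-16K^{-1}R_U(x,\delta)$ has mean zero.

Now let $W:=V/K$, which exceeds $1$ for large $J$, and set
\[
Y'(x,\theta):=\frac1W\#\{k\in I:\|n_kx-\theta\|\le3W\delta\}.
\]
This function has mean $y$ on $\T^2$ and variance at most $6\delta L/W$. By \eqref{Rvar},
\[
R_U(x,\delta)\le\frac4\delta\int_\T(Y-Y')^2d\theta+\frac4\delta\int_\T(Y'-y)^2d\theta .
\]
The second term has $L^1$ norm at most $24L/W\ll L/V$, so it is of type $\mathcal E$. To the first we apply \eqref{diag} with $\sigma_k=1$ and $u(t)=\one_{\|t\|\le3\delta}-W^{-1}\one_{\|t\|\le3W\delta}$, for which $\|u\|_{L^2}^2\le6\delta$. Hence $R_U(x,\delta)\le24L+\mathcal E$. Together with \eqref{total} and \eqref{bad}, this yields
\[
S_{H,I}\ge\Big(\frac1{24}-\frac{3072}K\Big)L+\mathcal E\ge\frac L{48}+\mathcal E .
\]

We finally sum over $I$, $H$, and $\lambda$. By \eqref{upper}, there is an absolute constant $c>0$ such that
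\[
\Delta_N^*(x)\ge cJ\log V-r(x),\qquad \|r\|_{L^1}\ll\frac{J\log V}V .
\]
Since $V\asymp J^{1/8}$, Markov's inequality completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proofmain}

Clearly (ii) implies (i). If (i) holds, then also $\Delta_N^*(x)=O_x(\Phi(N))$ on a set of positive measure, because $\Phi$ is nondecreasing. Both conditions in (iii) now follow from Corollary~\ref{cor}.

For completeness, we derive (ii) from (iii) by classical results. Let $a_i$ be the partial quotients of $x$ and $q_i$ the denominators of its convergents, and suppose that $q_m\le N<q_{m+1}$, so that $m\ll\log 2N$. For $n_k=k$ we have $\Delta_N(x)\ll a_1+\dots+a_{m+1}$; see \cite[Chapter~2, Section~3]{KN}. Diamond and Vaaler \cite{DV} proved that, for almost every $x$,
\[
a_1+\dots+a_{m+1}-\max_{i\le m+1}a_i=O_x(m\log m)\qquad(m\to\infty).
\]
By the first condition in (iii) and the Borel--Cantelli lemma, almost every $x$ satisfies $\|qx\|\ge1/(q\Phi(q))$ for all large $q$. As $\|q_ix\|<1/(a_{i+1}q_i)$, it follows that $a_{i+1}<\Phi(q_i)$ for all large $i$. Hence
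\[
\Delta_N(x)=O_x\big(\log N\log\log N+\Phi(N)\big),
\]
and the second condition in (iii) gives (ii). \qed

\section{Concluding remarks}\label{remarks}

\noindent 1. The proof of Theorem~\ref{thmA} also gives a uniform tail estimate. Take $G=\{x:\Delta_N^*(x)\le V\}$ in \eqref{key}, and use $\phi(t)\le t$ together with \eqref{beta}. For all $N$ beyond an absolute constant and $1\le V\le N^{1/3}$, we obtain
\[
\big|\{x\in\T:\ \Delta_N^*(x)>V\}\big|\gg\min\Big(1,\frac{\log N}V\Big).
\]

\medskip
\noindent 2. Let $A$ be any set of $L$ integers. By Lemma~\ref{cluster}(b) with $\varepsilon=2/L$, the set of $x$ for which some arc of length $1/L$ contains at least $U$ of the points $ax$ has measure $O(L/U^3)$. The fullest such arc therefore contains $O(L^{1/3})$ points on average. This may be compared with Knudsen's bound $O((L\log L)^{1/3})$ for the analogous problem of linear hashing modulo a prime \cite{Kn}.

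\medskip
\noindent 3. Both main proofs use that the sequence is increasing, and we have not treated distinct integers in arbitrary order. Nor have we found the best value of $c_0$. In view of Kesten's theorem, it is natural to ask whether Theorem~\ref{thmB} holds with $\Delta_N$ in place of $\Delta_N^*$ and with an exceptional set of measure $o(1)$.

\end{document}
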